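\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\Heis}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\Loop}{\mathcal L_{x_0}M}
\newcommand{\amb}{\mathrm{amb}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sF}{\mathsf F}
\newcommand{\sD}{\mathsf D}

\title{It\^o maps and the failure of the Hodge theorem\\ on loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
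\maketitle

\begin{abstract}
We study the $L^2$ de Rham complex of the based loop space of a compact Riemannian manifold with Brownian bridge measure, using an It\^o map as a chart. For simply connected manifolds its harmonic forms have been expected to compute the real cohomology of the loop space. We show that this is false. Every compact manifold of dimension at least $7$ has a metric for which the space of $L^2$ harmonic two-forms is infinite dimensional. In dimension at least $15$ one metric does this for a set of durations of the bridge which is dense in an interval $(0,T_*]$. There are corresponding examples in all higher degrees, and in degree two the conclusion also holds for forms based on Bismut tangent spaces. The harmonic forms come from the quadratic distortion of the centre of the Heisenberg group.
\end{abstract}

\section{Introduction}

One of the main reasons for developing a Sobolev calculus on path and loop spaces has been the hope of a Hodge theory, with a Brownian measure in place of Riemannian volume; see Gross \cite{Gross}, Elworthy--Li \cite{ELicm}. On flat Wiener space Shigekawa \cite{Shigekawa} constructed the $L^2$ de Rham complex and proved its exactness in positive degrees. In the presence of curvature the Bismut tangent spaces of Jones--L\'eandre \cite{JL} and Driver \cite{Driver} are not stable under brackets, which obstructs the usual definition of exterior differentiation. There are two ways round this which use the It\^o map $\I$ of a stochastic differential equation. The first replaces the loop space $\Loop$ by the submanifold $S$ of Wiener space on which the solution returns to its starting point: Airault--Malliavin \cite{AM}, Kusuoka \cite{Kusuoka}, Aida \cite{Aida93}, Kazumi--Shigekawa \cite{KS}. This gives a self-adjoint Hodge--Kodaira operator $\square^q$ on $q$-forms for every $q$. The second, due to Elworthy--Li \cite{EL,ELforms}, filters out the redundant noise of the equation. It gives Hodge decompositions on path spaces in degrees one and two.

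The central question, see for example the introduction to Aida \cite{Aida11}, is whether for compact simply connected $M$
\begin{equation}\label{hodge}
\ker\square^q\;\cong\;H^q(\Loop;\R).
\end{equation}
Kusuoka \cite{Kusuoka} announced that there is a map from left to right which is surjective for all $q$ and injective for $q=0,1$; see \cite[\S2]{Aida11}. Aida \cite{Aida11} proved (\ref{hodge}) for $q=1$ on loop groups. L\'eandre \cite{Leandre} obtained a de Rham theorem for a complex of forms which lie in all $L^p$ spaces, but this does not identify the kernel of a Laplacian. In the other direction Eberle \cite{Eberle} found manifolds for which $\square^0$ has no spectral gap. That concerns the spectrum near zero and is consistent with (\ref{hodge}). Injectivity for $q\ge2$ remained open.

Here we show that injectivity fails in every degree $q\ge2$. The right hand side of (\ref{hodge}) is finite dimensional, and we construct metrics for which the left hand side is not, Theorem \ref{main}. For example there is a metric on $S^7$ with
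\[
\dim\ker\square^2=\infty,\qquad\text{while}\qquad H^2(\mathcal L_{x_0}S^7;\R)=0 .
\]
Nor is (\ref{hodge}) restored by taking the duration $T$ of the bridge small. In higher dimensions there is one metric for which it fails at a dense set of small $T$.

The idea is as follows. We place in $M$ a region $U$ whose fundamental group contains a Heisenberg lattice, and which carries a class in $\pi_q(U)\otimes\R$ that is multiplied by $\kappa>1$ under the central generator $\zeta$. Since $\zeta^c$ has length about $\sqrt{4\pi c}$, there are $(q-1)$-cycles $\sA_c$ of loops of length about $2\sqrt{4\pi c}$ with $\sA_{c+1}$ homologous to $\kappa\sA_c$. So $\sA_c$ bounds a chain which runs off to infinity with geometrically decreasing coefficients. It also bounds a finite chain, because $U$ lies in a ball. Together these form an infinite $q$-cycle. Dually there is a closed $(q-1)$-form on the loops of $U$ with periods proportional to $\kappa^c$, and cutting it off near $\partial U$ and differentiating gives a closed $q$-form. The Brownian cost of a loop of $\sA_c$ is about $e^{-8\pi c/T}$, which balances $\kappa^{2c}$ exactly when $T=4\pi/\log\kappa$. Square integrability is then decided by factors $e^{O(\sqrt c)}$. We arrange these to favour the cycle and the form simultaneously.

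Section \ref{s:basic} describes the complex, states the theorem, and reduces it to the construction of cycles and closed forms with non-degenerate pairing. In section \ref{s:smear} we turn a finite dimensional chain of smooth loops into a functional on $L^2$ forms obeying Stokes' formula, Proposition \ref{guide}. Its norm is governed by the energy of the loops, up to a factor exponential in their length. The metric is built in section \ref{s:metric}, the cycles and forms in section \ref{s:forms}, and the proof is completed in section \ref{s:pairing}. Section \ref{s:bismut} gives the result in degree two for the spaces of Elworthy--Li, Theorem \ref{bismut}.

Several ingredients are borrowed. The conditional estimate for the derivative of $\I$ is that of Aida--Elworthy \cite{AE} and Elworthy--Li \cite{EL}. The processes of section \ref{s:smear} are relatives of the bridges of Elworthy--Truman \cite{ET} and Delyon--Hu \cite{DH}. The use of distorted subgroups goes back to Gromov \cite{Gromov}. The dense set of times comes from the point spectrum of the lamplighter group, found by Grigorchuk--\.Zuk \cite{GZ}; see also Dicks--Schick \cite{DS}. The nearest negative results we know are Eberle's, whose examples also trap loops in part of $M$, and Carron's \cite{Carron}, on finite dimensional manifolds with heat kernel weight. In Carron's examples the cohomology is infinite dimensional and some classes have no harmonic representative. Here there are too many harmonic forms.

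\tableofcontents

\section{Basic assumptions}\label{s:basic}

Throughout $M$ is a compact connected manifold of dimension $n$ without boundary, with smooth Riemannian metric $g$, base point $x_0$ and heat kernel $p_t$ for $\frac12\Delta$. Let $\mu$ be the Brownian bridge measure on the space $\Loop$ of continuous loops $[0,T]\to M$ at $x_0$. The letters $C$ and $a$ denote constants which may change from line to line. They may depend on all fixed data, but not on running indices. The dependence of numbered constants will be stated.

\subsection{The It\^o map and the conditioned measure}

Let $\Omega=C_0([0,T];\R^m)$, with Wiener measure $\PP$, canonical process $B$, filtration $\mathcal F_*$ and Cameron--Martin space $H$. Let $X(x):\R^m\to T_xM$ be linear and smooth in $x$, with adjoint $Y(x)$.

\medskip\noindent{\bf Assumption $(X)$.} $X(x)Y(x)$ is the identity, and the connection $\nabla_vV=X\,d(YV)(v)$ is the Levi-Civita connection.
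\medskip

This holds for the gradient system of any isometric embedding in $\R^m$, the case considered in \cite{Kusuoka}. The solution of
\begin{equation}\label{sde}
dx_t=X(x_t)\circ dB_t
\end{equation}
from $x_0$ is then a Brownian motion, and $\I$ is the map $B\mapsto x$. By \cite[\S3.1]{EL} its $H$-derivative $v_t=T\I_t(h)$ satisfies the covariant It\^o equation
\begin{equation}\label{filter}
Dv_t=\nabla_{v_t}X(\tilde{/\!/}_t\,d\beta_t)-\tfrac12\mathrm{Ric}^{\#}(v_t)\,dt+X(x_t)\dot h_t\,dt .
\end{equation}
Here the redundant noise $\beta$ is a Brownian motion independent of $x$, and $\tilde{/\!/}_t$ is an orthogonal transformation determined by $x$.

Let $\PP_0$ be $\PP$ conditioned on $x_T=x_0$. Thus for $t<T$
\begin{equation}\label{density}
d\PP_0=\frac{p_{T-t}(x_t,x_0)}{p_T(x_0,x_0)}\,d\PP\qquad\text{on }\mathcal F_t .
\end{equation}
Taking quasi-continuous versions maps the Hilbert space valued Malliavin test functionals $\D^\infty$ continuously into each $L^p(\PP_0)$, $p<\infty$; see Sugita \cite{Sugita}. We always use these versions. By (\ref{density}), under $\PP_0$ the process $x$ has law $\mu$, while $\beta$ is still a Brownian motion independent of $x$ and (\ref{filter}) still holds.

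\begin{lemma}[cf.\ \cite{AE}, {\cite[\S3.2]{EL}}]\label{TI}
Set $\|T\I\|=\sup_t|T\I_t|_{L(H;T_{x_t}M)}$. For $p<\infty$ there is a constant $C_p$ with $\E_0\{\|T\I\|^p\,|\,x\}\le C_p$ almost surely.
\end{lemma}

\begin{proof}
Given $x$, parallel translation turns (\ref{filter}) into a linear It\^o equation driven by $\beta$. Its coefficients are non-random and bounded independently of $x$. So the suprema of its fundamental solution and of the inverse have all moments bounded independently of $x$. Apply variation of constants.
\end{proof}

\subsection{The $L^2$ de Rham complex}

The measure $\PP_0$ is carried by $S=\{x_T=x_0\}$, with tangent spaces $T_\omega S=\ker T_\omega\I_T\subset H$. Let $L^2\Lambda^q$ be the space of $L^2(\PP_0)$ sections of $\Lambda^qT^*S$, with Hilbert--Schmidt norms on the fibres. Let $\mathcal D^q$ consist of the restrictions to $S$ of elements of $\D^\infty(\Lambda^qH^*)$. Exterior differentiation on Wiener space induces a closable operator $\mathcal D^q\to\mathcal D^{q+1}$, \cite{Kusuoka,KS}. Write $d$ for its closure and $\square^q$ for the self-adjoint operator $dd^*+d^*d$ on $L^2\Lambda^q$. Then
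\[
\ker\square^q=\ker d\cap(d\mathcal D^{q-1})^\perp ,
\]
which is also the reduced $L^2$ cohomology. (Some authors define $\square^q$ as a Friedrichs extension. The definitions agree by Shigekawa's essential self-adjointness theorem for submanifolds of Wiener space, for which see \cite[\S2]{Aida11}. We make no use of that theorem.)

A \emph{cylindrical form} $\phi$ is the pull back of a smooth form on a product of copies of $M$ by evaluation at finitely many times. Then $\I^*\phi\in\D^\infty$ and $d\I^*\phi=\I^*d\phi$. We put
\[
\|\phi\|_S=\big\|\I^*\phi|_S\big\|_{L^2\Lambda^q}\;\le\;\|\phi\|_{\amb}=\big(\E_0|\I^*\phi|^2_{\Lambda^qH^*}\big)^{1/2}.
\]

\subsection{The main theorem}

Set $T_*=4\pi/\log2$ and
\[
\mathcal T=\Big\{\frac{4\pi}{\log(1/\cos\vartheta)}\;:\;\vartheta\in\pi\mathbf Q,\ \frac\pi3\le\vartheta<\frac\pi2\Big\}.
\]
This is a dense subset of $(0,T_*]$.

\begin{theorem}\label{main}
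Let $q\ge2$, let $M$ be a compact connected manifold of dimension $n\ge2q+3$, and let $x_0\in M$.
\begin{enumerate}
\item[(i)] There is a smooth metric on $M$ such that $\ker\square^q$ is infinite dimensional for $T=T_*$ and every $X$ satisfying Assumption $(X)$.
\item[(ii)] If also $n\ge15$, there is a smooth metric for which this holds for every $T\in\mathcal T$.
\end{enumerate}
The metric may be prescribed outside a coordinate ball about $x_0$.
\end{theorem}

If $M$ is simply connected its loop space has finite Betti numbers, by Serre \cite{Serre}. Since scaling the metric scales $T$, we obtain:

\begin{corollary}
Let $T>0$ and $q\ge2$. Every compact simply connected manifold of dimension at least $2q+3$ has a metric for which (\ref{hodge}) is false.
\end{corollary}

The theorem will come from the following criterion.

\begin{lemma}\label{criterion}
Suppose that for each $k=0,1,2,\dots$ there are
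\begin{enumerate}
\item[(a)] a continuous linear functional $Z_k$ on $L^2\Lambda^q$ vanishing on $d\mathcal D^{q-1}$;
\item[(b)] cylindrical $q$-forms $\phi_{k,i}$ with $\sup_i\|\phi_{k,i}\|_{\amb}<\infty$ and $\lim_i\|d\phi_{k,i}\|_{\amb}=0$.
\end{enumerate}
Suppose also that $\lim_iZ_{k'}(\I^*\phi_{k,i})$ exists, and is non-zero if and only if $k'=k$. Then $\ker\square^q$ is infinite dimensional.
\end{lemma}

\begin{proof}
Let $\varphi_k$ be a weak limit point of $\I^*\phi_{k,i}|_S$. The graph of $d$ is weakly closed, so $d\varphi_k=0$. Subtracting from $\varphi_k$ its projection on the closure of $d\mathcal D^{q-1}$ gives a harmonic form and does not change the values of the $Z_{k'}$. These harmonic forms are therefore linearly independent.
\end{proof}

\section{From chains of smooth loops to functionals on $L^2$ forms}\label{s:smear}

In this section $\R^n$ is identified with a coordinate neighbourhood of $x_0=0$, the metric $g$ is Euclidean near $0$, and $T\le T_*$. We write $|\cdot|$ for the Euclidean norm, $|\cdot|_g$ for the Riemannian one, and $\mathcal E(\gamma)=\frac12\int_0^T|\dot\gamma|_g^2\,dt$.

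\subsection{Guided shifts}

\begin{definition}
A \emph{guide} is a pair $(\gamma,\nu)$, where $\nu\ge2/T$ and $\gamma:[0,T]\to\R^n$ is a smooth loop at $0$ with $\gamma_t=0$ for $t\ge T-1/\nu$. For $U_0\subset\R^n$ compact, it is \emph{of type} $(U_0,C_0)$ if $\gamma$ lies in $U_0$ and
\[
\sup_t|\dot\gamma_t|_g\le C_0\nu,\qquad\int_0^T\Big|\frac{D\dot\gamma}{dt}\Big|_g\,dt\le C_0\nu .
\]
A \emph{cube} $F$ is a smooth family of guides indexed by $\theta\in[0,1]^q$, and $\nu_F$ is the least value of $\nu$ on it. A countable family of cubes is \emph{admissible of type} $(U_0,C_0)$ if all but finitely many of them consist of guides of that type, $\sum_F\nu_F^{-4}<\infty$, and on each cube
\[
\nu+|\partial_\theta\nu|+|\partial_\theta\gamma_t|+|\partial_\theta\dot\gamma_t|\le C\nu_F^a .
\]
\end{definition}

\begin{proposition}\label{guide}
There is a constant $C_1$, depending only on $C_0$ and the germ of $g$ along $U_0$, with the following property. Take $T\le T_*$, any $X$ satisfying Assumption $(X)$, an admissible family of type $(U_0,C_0)$, and $\varepsilon_0>0$. Then there is an event $\Omega_1$ with $\PP(\Omega_1)\ge\frac12$, and to each guide of the family we can associate continuous processes in $\R^m$ and $\R^n$, written $B^\theta$ and $x^\theta$ on a cube $F$, such that:
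\begin{enumerate}
\item[(i)] $B^\theta_t$ and $x^\theta_t$ are smooth in $\theta$ for $t<T$, and $x^\theta_t$ is jointly continuous with $x^\theta_0=x^\theta_T=0$. On $\Omega_1$ we have $|x^\theta_t-\gamma^\theta_t|<\varepsilon_0$ for all $\theta$ and $t$.
\item[(ii)] For each $\theta$,
\[
\PP\big(\Omega_1\cap\{B^\theta\in\cdot\,\}\big)\le C\exp\big(\mathcal E(\gamma^\theta)+C_1\nu(\theta)\big)\,\PP_0 .
\]
\item[(iii)] For each $\theta$, the derivatives $\partial_iB^\theta$ in $\theta$ lie in $H$, with $\|\partial_iB^\theta\|_{L^p(\PP;H)}\le C_p\nu_F^a$ for $p<\infty$. Almost surely on $\Omega_1$,
\[
\I(B^\theta)=x^\theta,\qquad T_{B^\theta}\I(\partial_iB^\theta)=\partial_ix^\theta,\qquad\partial_iB^\theta\in T_{B^\theta}S .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) \emph{Construction.} In the chart write (\ref{sde}) in It\^o form as $dx=X(x)dB+A(x)dt$, and regard $g(x)$ as a matrix. Take $\varepsilon\le\min(\varepsilon_0,1)$ so small that $g$ is Euclidean on the ball of radius $2\varepsilon$ about $0$. Put $\hat\xi=\varphi(|\xi|/\varepsilon)\xi$, where $\varphi$ is a fixed smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For constants $\Lambda,\lambda_0\ge1$ set
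\begin{gather*}
\lambda=\Lambda\nu+\lambda_0,\qquad\lambda_t=\lambda+\frac1{T-t},\\
V_t(\xi)=g(\gamma_t+\hat\xi)^{-1}g(\gamma_t)(\dot\gamma_t-\lambda_t\xi)-\dot\gamma_t .
\end{gather*}
For $t\le T-1/\nu$ we have $\lambda_t\le2\lambda$. At later times $V_t(\xi)=-\lambda_t\xi$. On $[0,T)$ define
\begin{align}
d\xi_t&=X(\gamma_t+\hat\xi_t)\,dB_t+\big(A(\gamma_t+\hat\xi_t)+V_t(\xi_t)\big)dt,\qquad\xi_0=0,\label{xi}\\
x^\theta_t&=\gamma_t+\xi_t,\qquad dB^\theta_t=dB_t+Y(\gamma_t+\hat\xi_t)\big(\dot\gamma_t+V_t(\xi_t)\big)dt.\label{shift}
\end{align}
These have versions smooth in $\theta$, \cite{Kunita}. Until the exit time $\mathsf t$ of $\xi$ from the ball of radius $\varepsilon$, the process $x^\theta$ solves (\ref{sde}) driven by $B^\theta$.

Below, the constants in $O(\cdot)$ depend only on $C_0$ and on bounds for $g$, $g^{-1}$ and two derivatives of $g$ within $2\varepsilon$ of $U_0$. For small $\varepsilon$ they therefore depend only on $C_0$ and the germ of $g$, and the same will be true of $\Lambda$. On the finitely many exceptional cubes the constants may be larger, but $\nu$ is bounded. For those cubes the required inequalities are obtained by decreasing $\varepsilon$ and increasing $\lambda_0$, which affects only $C$.

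We have $V_t(0)=0$ and $DV_t=-\lambda_t\,\mathrm{Id}+O(\nu+\lambda_t\varepsilon)$. So for $\Lambda$ large and $\varepsilon$ small
\begin{equation}\label{contract}
\langle DV_t(\xi)v,v\rangle\le-\tfrac34\lambda_t|v|^2,\qquad\langle V_t(\xi),\xi\rangle\le-\tfrac34\lambda_t|\xi|^2 .
\end{equation}

(2) \emph{Moments.} In steps (2) and (3) the constants do not depend on $F$ or $\lambda_0$, and exponents $a$ do not depend on $p$. Put $\lambda_F=\Lambda\nu_F+\lambda_0$. For even $p$, It\^o's formula, (\ref{contract}) and Young's inequality show that the drift of $|\xi_t|^p$ is at most
\[
-\tfrac23p\lambda_t|\xi_t|^p+C_p\lambda_t^{1-p/2}.
\]
The quadratic variation of $|\xi_t|^p$ has density at most $C_p|\xi_t|^{2p-2}$. Since $\dot\lambda_t\le\lambda_t^2$, a large multiple of $\lambda_t^{-p/2}$ is a supersolution of the differential inequality for $\E|\xi_t|^p$. With the Burkholder--Davis--Gundy inequality this gives
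\begin{equation}\label{mom}
\E|\xi_t|^p\le C_p\lambda_t^{-p/2},\qquad\E\sup_t|\xi_t|^p\le C_p\lambda_F^{1-p/2}.
\end{equation}
In particular $\int_0^T\lambda_t|\xi_t|\,dt<\infty$ almost surely. So $B^\theta$ and $\xi$ extend continuously to $T$, with $\xi_T=0$.

The derivative $v=\partial_i\xi$ solves a linear equation. Its homogeneous diffusion coefficient is bounded, and by (\ref{contract}) its drift matrix is bounded above as a quadratic form. Up to time $T-1/\nu$ its inhomogeneous terms are at most $C\lambda_F^a(1+|\xi_t|)$. After that time $u_t=v_t/(T-t)$ satisfies
\[
du_t=D_\xi[X(\hat\xi)]u_t\,dB_t+\Big(D_\xi[A(\hat\xi)]u_t-\lambda u_t-\frac{(\partial_i\lambda)\,\xi_t}{T-t}\Big)dt .
\]
By (\ref{mom}), $\|\xi_t\|_{L^p}/(T-t)$ is integrable in $t$. The usual Gronwall estimate on the two intervals now yields
\begin{equation}\label{dmom}
\Big\|\sup_t\frac{|\partial_i\xi_t|}{T-t}\Big\|_{L^p}\le C_p\lambda_F^a .
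\end{equation}
From (\ref{shift}),
\[
\Big|\frac d{dt}\partial_iB^\theta_t\Big|\le C\lambda_F^a(1+|\xi_t|)\Big(1+\frac{|\partial_i\xi_t|}{T-t}\Big).
\]
This proves the bound in (iii), once $\lambda_0$ is fixed.

(3) \emph{The event $\Omega_1$.} For $p>q$ apply the inequality $\|\xi_t\|_\infty\le C\|\xi_t\|_{L^p}^{1-q/p}\|\xi_t\|_{W^{1,p}}^{q/p}$ on $[0,1]^q$. By (\ref{mom}), (\ref{dmom}) and H\"older's inequality,
\[
\E\sup_{\theta,t}|\xi_t|^p\le C_p\lambda_F^{(1-p/2)(1-q/p)+aq}\le C_p\lambda_F^{-4}
\]
for large $p$. Let $\Omega_1$ be the event that $\sup_{\theta,t}|\xi_t|<\varepsilon$ on every cube. Its complement has probability at most $C\sum_F\lambda_F^{-4}$, which is less than $\frac12$ for $\lambda_0$ large. Also (\ref{dmom}) and Morrey's inequality make $\theta\mapsto\xi_t$ equicontinuous as $t$ varies. This gives joint continuity up to $T$, and (i) follows.

(4) \emph{The density.} For $\xi=x-\gamma_t$ with $|\xi|<\varepsilon$, the extra drift $\dot\gamma_t+V_t(\xi)$ is the gradient of
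\[
\psi(t,x)=g_{\gamma_t}(\dot\gamma_t,\xi)-\tfrac12\lambda_t\,g_{\gamma_t}(\xi,\xi).
\]
By Girsanov's theorem and It\^o's formula, on $\mathcal F_t$ the law of $B^\theta$ restricted to $\{\mathsf t>t\}$ has a density with respect to $\PP$. This density vanishes unless $x=\I(B)$ stays within $\varepsilon$ of $\gamma$ up to time $t$, and then equals
\begin{equation}\label{gir}
\exp\Big(\psi(t,x_t)-\int_0^t\big(\partial_r\psi+\tfrac12|\nabla\psi|_g^2+\tfrac12\Delta\psi\big)(r,x_r)\,dr\Big).
\end{equation}
Expand $g(x)^{-1}$ about $\gamma_t$. The terms $\pm\lambda_tg_\gamma(\dot\gamma,\xi)$ cancel, and the remaining terms linear in $\xi$ combine to give the geodesic operator:
\begin{align*}
\partial_t\psi+\tfrac12|\nabla\psi|_g^2={}&-\tfrac12|\dot\gamma|_g^2+g_\gamma\Big(\frac{D\dot\gamma}{dt},\xi\Big)+\tfrac12(\lambda_t^2-\dot\lambda_t)\,g_\gamma(\xi,\xi)\\
&+O\big((\nu^2+\nu\lambda_t+\lambda_t^2\varepsilon)|\xi|^2\big).
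\end{align*}
The error term is absent for $t\ge T-1/\nu$. Since $\lambda_t^2-\dot\lambda_t\ge\lambda^2$, the last two terms have non-negative sum when $\Lambda$ is large and $\varepsilon$ small. The second term has integral $O(\nu)$. Moreover $\Delta\psi=O(\lambda)$ before time $T-1/\nu$, and $\Delta\psi=-n\lambda_t$ afterwards. So for $t$ near $T$ the expression (\ref{gir}) is at most
\[
C(T-t)^{-n/2}\exp\Big(-\frac{|x_t|^2}{2(T-t)}\Big)\exp\big(\mathcal E(\gamma)+O(\lambda)\big).
\]
Comparison with the Dirichlet kernel of the Euclidean ball of radius $2\varepsilon$ gives $p_r(x,0)\ge\frac12(2\pi r)^{-n/2}e^{-|x|^2/2r}$ for $|x|\le\varepsilon$ and $r$ small. By (\ref{density}), the inequality in (ii) therefore holds on $\mathcal F_t$ for all $t$ near $T$, with $C_1=O(\Lambda)$. These $\sigma$-algebras generate $\mathcal F_T$, so (ii) follows.

(5) \emph{Tangency.} Fix $\theta$. Before $\mathsf t$, pathwise uniqueness gives $x^\theta=\I(B^\theta)$. Differentiating (\ref{xi}) and (\ref{shift}) shows that $v=\partial_ix^\theta$ solves
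\[
dv=DX(x^\theta)v\,dB^\theta+DA(x^\theta)v\,dt+X(x^\theta)\,d(\partial_iB^\theta).
\]
Variation of constants gives Bismut's formula \cite[\S3.1]{EL} for $T_{B^\theta}\I_t(\partial_iB^\theta)$. Now let $t\to T$, using (ii) and the convergence $T\I_t\to T\I_T$ in $\D^\infty$. Since $v_t\to0$ by (\ref{dmom}), the vector $\partial_iB^\theta$ is tangent to $S$.
\end{proof}

\subsection{Stokes' formula}

For a cube $F$ of the family and $\varphi\in L^2\Lambda^q$ set
\[
Z_F(\varphi)=\int_{[0,1]^q}\E\big\{1_{\Omega_1}\,\varphi_{B^\theta}(\partial_1B^\theta,\dots,\partial_qB^\theta)\big\}\,d\theta .
\]
Make the same definition for faces of $F$, and extend it linearly to finite chains. Degenerate cubes give zero and will be ignored. By Proposition \ref{guide} and the Cauchy--Schwarz inequality $Z_F$ is well defined, and
\begin{equation}\label{Znorm}
\|Z_F\|\le C\nu_F^a\exp\Big(\tfrac12\max_F\big(\mathcal E(\gamma)+C_1\nu\big)\Big).
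\end{equation}
Write $x^F$ for the random cube of loops $\theta\mapsto x^\theta$. By Proposition \ref{guide}(iii), for cylindrical $\phi$,
\begin{equation}\label{Zcyl}
Z_F(\I^*\phi)=\E\Big\{1_{\Omega_1}\int_{x^F}\phi\Big\}.
\end{equation}

\begin{corollary}\label{stokes}
$Z_F(d\varphi)=Z_{\partial F}(\varphi)$ for all $\varphi\in\mathcal D^{q-1}$.
\end{corollary}

\begin{proof}
Suppose $\varphi$ is the restriction of a form in finitely many variables $B_{t_j}$, $t_j<T$, with $C_b^\infty$ coefficients. Apply Stokes' theorem to $\theta\mapsto(B^\theta_{t_j})_j$ for each sample point. This is enough because $\Omega_1$ does not depend on $\theta$. Such forms are dense in $\D^\infty(\Lambda^{q-1}H^*)$, and both sides are continuous there.
\end{proof}

\section{Construction of the metric}\label{s:metric}

\subsection{Two groups}

Let $\Heis=\R^2\times\R$ be the Heisenberg group, with product and left invariant metric
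\[
(w,c)(w',c')=(w+w',\,c+c'+\tfrac12w\wedge w'),\qquad|dw|^2+(dc-\tfrac12w\wedge dw)^2 .
\]
Write $\zeta^r=(0,r)$. The lattice $\Gamma=(2\Z)^2\times\Z$ has compact quotient $N_0=\Gamma\backslash\Heis$, and $\zeta$ generates its centre.

\begin{lemma}\label{heis}
(a) $d_\Heis(\zeta^0,(w,c))\ge\sqrt{4\pi|c|}-|w|-2\pi$.

(b) Fix $w_0\in\R^2$ with $\rho=|w_0|>0$. For large real $c$ there is a horizontal lift $\Upsilon_c$ of a circular arc, from $\zeta^0$ to $(w_0,c)$, of length $\sqrt{4\pi c}-\rho+o(1)$. It depends smoothly on $c$, with derivatives bounded by powers of $c$.
\end{lemma}

\begin{proof}
Along a path of length $l$ from $\zeta^0$ to $(w,c)$, the number $c$ differs from the signed area $\frac12\int w\wedge dw$ by at most $l$. Close the projected curve by a chord and use the isoperimetric inequality. This gives $4\pi|c|\le(l+|w|)^2+4\pi l\le(l+|w|+2\pi)^2$, which is (a).

For (b), the major arc of radius $R$ on a chord of length $\rho$ has length $2\pi R-\rho+O(R^{-2})$ and encloses area $\pi R^2+O(R^{-1})$. Solve for $R$ in terms of the area $c$ and lift the arc.
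\end{proof}

We also need a finitely presented group $G$ and an element $\mathsf m=\sum_i\eta_i$ of $\Z G$, where the finite list $(\eta_i)$ of elements of $G$ is symmetric under inversion. The metric will work for every $T$ satisfying:

\medskip\noindent{\bf Condition $(R)$.} $T=4\pi/\log\kappa$, where $\kappa\ge2$ and there is a non-zero $f\in\R G$ with $f\mathsf m=(4/\kappa)f$.
\medskip

Elements of $\R G$ are finitely supported functions on $G$. For Theorem \ref{main}(i) take $G$ trivial and $\mathsf m=1+1$, so that $\kappa=2$. For (ii) use the following known computation.

\begin{lemma}[\cite{GZ,DS,GLSZ}]
There are $G$ and $\mathsf m$ for which every $T\in\mathcal T$ satisfies Condition $(R)$.
\end{lemma}

\begin{proof}
The lamplighter group $(\Z/2)\wr\Z$, with lamp $\mathsf a$ and shift $t$, embeds in a finitely presented group $G$, \cite{GLSZ}. The elements $e_j=\frac12t^j(1+\mathsf a)t^{-j}$ are commuting idempotents. Take
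\[
\mathsf m=t+\mathsf at+t^{-1}+t^{-1}\mathsf a=2(e_0t+t^{-1}e_0).
\]
Given $\vartheta$ as in the definition of $\mathcal T$, choose $l\ge2$ with $(l+1)\vartheta\in\pi\Z$. Put $u=(1-e_0)e_1\cdots e_{l-1}(1-e_l)$. The elements $u_j=ut^j$, $1\le j\le l$, are linearly independent. They satisfy $u_j\mathsf m=2(u_{j+1}+u_{j-1})$, where $u_0$ and $u_{l+1}$ are read as zero. So $f=\sum_j\sin(j\vartheta)u_j$ has $f\mathsf m=4\cos\vartheta\,f$.
\end{proof}

\subsection{The region $U$}

Let $Q$ be a compact Riemannian manifold with base point $o_Q$ and fundamental group $G$: a point in case (i), and a four-manifold in case (ii). Give $N=N_0\times Q$ the product metric $g_N$ and the base point $o=(\Gamma\zeta^0,o_Q)$. Attach a $q$-sphere $\mathsf s$ to $N$ at $o$, and then a $(q+1)$-cell along
\begin{equation}\label{relation}
\sum_i\zeta\eta_i\cdot\mathsf s-4\mathsf s\;\in\;\pi_q(N\vee S^q).
\end{equation}
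The resulting complex $K$ has fundamental group $\Gamma\times G$. It retracts onto $N$, because (\ref{relation}) is killed by collapsing $\mathsf s$.

Our hypotheses on $n$ say that $n\ge2\dim K+1$. So there is a smooth compact domain $U\subset\R^n$ homotopy equivalent to $K$, and the corresponding map $N\to U$ may be taken to be a smooth embedding in the interior. The retraction is then homotopic to a smooth map $\varpi_N:U\to N$ which near $N$ is the projection of a tubular neighbourhood. Let $\varpi:U\to N_0$ be its first component. Take $x_0\ne o$ in the fibre of the tubular neighbourhood over $o$, and join it to $o$ by a fixed segment in that fibre.

Choose a metric $g_0$ on $U$ such that $g_0\ge\varpi_N^*g_N$, with equality on $TN$, and such that $g_0$ has constant coefficients near $x_0$. To obtain it, make $\varpi_N$ a Riemannian submersion near $N$ with $N$ horizontal, use a large multiple of the Euclidean metric elsewhere, and patch by a partition of unity. Since $\varpi_N$ does not increase lengths, $N$ is totally geodesic. After an affine change of coordinates, $x_0=0$ and $g_0$ is Euclidean near $0$. We identify $\R^n$ with a coordinate neighbourhood of the given base point of $M$.

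\subsection{Chains of loops}

Let $\mathcal Y$ be the space of triples $(r,\mathsf p,\mathsf l)$. Here $0\le r\le1$, $\mathsf p$ is a path in $Q$ from $o_Q$, and $\mathsf l$ is a loop in the interior of $U$ based at the point $(\Gamma\zeta^r,\mathsf p(1))$ of $N$. By the usual approximation theorems all cubes of paths may be taken smooth, with the paths constant near their ends.

Regard $\mathsf s$ as a $(q-1)$-cube $u\mapsto\mathsf s_u$ of loops at $o$, equal to the constant loop on the boundary. Fix a loop $\mathsf p_\eta$ in $Q$ representing each $\eta\in G$. For $r=0,1$ let $\sA^\eta_r$ be the cycle $u\mapsto(r,\mathsf p_\eta,\mathsf s_u)$ in $\mathcal Y$.

\begin{lemma}\label{chain}
For each $\eta\in G$ there is a $q$-chain $\sF^\eta$ in $\mathcal Y$ with
\[
\partial\sF^\eta=\sum_i\sA_1^{\eta\eta_i}-4\sA_0^\eta .
\]
The loops $\mathsf l$ which occur in it belong to finitely many smooth cubes that do not depend on $\eta$.
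\end{lemma}

\begin{proof}
The pairs $(r,\mathsf p)$ form a contractible space. Hence conjugating $\mathsf l$ by the path $t\mapsto(\Gamma\zeta^{rt},\mathsf p(t))$ gives a homotopy equivalence of $\mathcal Y$ with the space of loops in $U$ at $o$. It sends $\sA^\eta_r$ to the Hurewicz image of $\zeta^r\eta\cdot\mathsf s$, considered in $\pi_{q-1}$ of the loop space. As (\ref{relation}) vanishes in $\pi_q(U)$, this gives the chain for $\eta=1$.

For general $\eta$, put $\mathsf p_\eta$ in front of every path $\mathsf p$ in that chain. Then add the cylinders given by homotopies from $\mathsf p_\eta*\mathsf p_{\eta_i}$ to $\mathsf p_{\eta\eta_i}$ and from $\mathsf p_\eta*\mathsf p_1$ to $\mathsf p_\eta$, keeping $\mathsf l=\mathsf s_u$.
\end{proof}

Let $U_0$ be a compact subset of the interior of $U$ containing $N$, the segment from $x_0$ to $o$, and all these loops $\mathsf l$. Under Condition $(R)$,
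\begin{equation}\label{boundaryY}
\partial\Big(\tfrac14\sum_\eta f(\eta)\sF^\eta\Big)=\kappa^{-1}\sum_\eta f(\eta)\sA_1^\eta-\sum_\eta f(\eta)\sA_0^\eta .
\end{equation}

We turn these chains into chains of guides. Take a non-zero $w_0\in(2\Z)^2$, to be fixed shortly, and put $\rho=|w_0|$. Take an integer $k\ge0$ and a large integer $c$. For $(r,\mathsf p,\mathsf l)\in\mathcal Y$ put
\[
\ell=\sqrt{4\pi(c+r)},\qquad\nu=\ell/T .
\]
Let $\gamma$ be the loop which follows in turn:
\begin{enumerate}
\item[1.] the segment from $x_0$ to $o$, in time $1/\nu$;
\item[2.] the path $(\Gamma\Upsilon_{c+r},\mathsf p)$ in $N$, in time $T/2-2/\nu$;
\item[3.] the loop $\mathsf l$, in time $1/\nu$;
\item[4.] the reverse of $(\Gamma\Upsilon_{c+r-k},\mathsf p)$, in time $T/2-2/\nu$;
\item[5.] the segment back to $x_0$, in time $1/\nu$.
\end{enumerate}
It then rests at $x_0$ for time $1/\nu$. The arcs $\Upsilon$ are run at constant speed, except during their first and last $1/\nu$ units of time. There the speed passes monotonically from or to zero by a fixed smooth profile. The other paths are linearly reparametrised. The class of $\gamma$ in $\pi_1(U)$ is $\zeta^k$.

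The guide $(\gamma,\nu)$ depends on $c$ and $r$ only through $c+r$. So (\ref{boundaryY}) gives $q$-chains $\sF_c$ and $(q-1)$-cycles $\sA_c$ of guides, with $\sA_c$ coming from $\sum_\eta f(\eta)\sA_0^\eta$, such that
\begin{equation}\label{boundary}
\partial\sF_c=\kappa^{-1}\sA_{c+1}-\sA_c .
\end{equation}

\begin{lemma}\label{energy}
There is a constant $C_0$, independent of $f$, $T$, $k$ and $w_0$, with the following property. For some $c_0=c_0(f,T,k,w_0)$ the cubes of the $\sF_c$ and their faces, $c\ge c_0$, consist of guides of type $(U_0,C_0)$ for $g_0$, and
\[
\mathcal E(\gamma)\le\frac{2(\ell-\rho)^2}T+C_0\nu .
\]
The cubes of the $\sF_c$ form an admissible family.
\end{lemma}

\begin{proof}
Pieces 1, 3 and 5 come from fixed compact families and take time $1/\nu$. Their speed, energy and integrated acceleration are therefore at most a fixed multiple of $\nu$. The paths $\mathsf p$ come from a compact family which depends on $f$, but take time of order $T$. For them the three quantities are bounded independently of $c$, and so are less than $\nu$ for large $c$.

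For large $c$ each arc has length at most $\ell-\rho+1$ and speed at most $(\ell-\rho+1)/(T/2-4/\nu)$. So the two arcs have total energy at most
\[
\frac{2(\ell-\rho+1)^2}{T(1-8/\ell)}\le\frac{2(\ell-\rho)^2}T+40\nu .
\]
The covariant acceleration of a horizontal lift is the lift of the acceleration in the plane, and $N$ is totally geodesic. Each arc turns through an angle less than $2\pi$, so its integrated acceleration is at most $2+2\pi$ times its greatest speed.

Finally the number of cubes in $\sF_c$ does not depend on $c$, the derivatives in $\theta$ are bounded by powers of $c$, and $\nu^4$ is comparable to $c^2$. This gives admissibility.
\end{proof}

Let $C_1$ be given by Proposition \ref{guide} for $U_0$, $C_0$ and $g_0$. We now fix $w_0$ so that
\begin{equation}\label{rho}
4\rho\ge C_0+C_1+2 .
\end{equation}

\subsection{A closed form on the cover, and the final metric}

Let $\tilde U$ be the universal cover of $U$, and $\hat U=G\backslash\tilde U$ the cover with group $\Gamma$. The map $\varpi$ lifts to maps from both into $\Heis$, also written $\varpi$, which send the base points to $\zeta^0$.

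Triangulate $U$ and take a cellular homotopy equivalence $U\to K$. Pull back cochains by its lift, and then apply Whitney's map from simplicial cochains to forms, using a smooth partition of unity. The result is an equivariant cochain map which induces the de Rham isomorphism. It sends finitely supported cochains to compactly supported forms, and commutes with locally finite sums. Let $\alpha_0$ be the image of the cochain which is $1$ on the cell $\mathsf s$ of $\tilde K$ and $0$ on all other cells. Under Condition $(R)$ put
\[
\alpha=\sum_{c\in\Z,\ \eta\in G}\kappa^cf(\eta)\,\big((w_0,c),\eta\big)_*\alpha_0 .
\]
The corresponding cochain vanishes on the cells of $\tilde N$. It vanishes on all translates of (\ref{relation}) because, by the symmetry of $\mathsf m$,
\[
\kappa^{c+1}\sum_if(\eta\eta_i)=\kappa^{c+1}(f\mathsf m)(\eta)=4\kappa^cf(\eta).
\]
So $\alpha$ is a closed $q$-form, and its integral over the sphere $((w_0,c),\eta)\mathsf s$ is $\kappa^cf(\eta)$.

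There is a constant $b$, depending only on $w_0$ and $\alpha_0$, such that at points of the support of $\alpha$ with $\varpi=(w,c)$ we have $|w|+2\pi\le b$. At such points $|\alpha|\le C\kappa^c$. Define, on $\tilde U$ or $\hat U$,
\[
\mathsf d_k=d_\Heis(\zeta^0,\varpi)+d_\Heis(\varpi,\zeta^k).
\]
By Lemma \ref{heis}(a), at points of the support with $c\ge k$ we have $\mathsf d_k+2b\ge2\sqrt{4\pi(c-k)}$. Since $\log\kappa=4\pi/T$, it follows that
\begin{equation}\label{growth}
|\alpha|^2\le C\exp\Big(\frac{(\mathsf d_k+2b)^2}{2T}\Big).
\end{equation}

Choose a smooth function $z:M\to[0,3]$ which is $0$ near $U_0$ and $3$ near the closure of $M\setminus U$. Multiply $g_0$ by a function which is at least $1$, equal to $1$ near $U_0$, and large on the support of $dz$. We obtain a metric $g$ on $U$ with
\begin{equation}\label{wall}
|v|_g\ge|T\varpi(v)|+(2b+5)\,|dz(v)|,\qquad v\in TU .
\end{equation}
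Extend $g$ to $M$ in any way. \emph{This is the metric of Theorem \ref{main}.} It does not depend on $f$, $T$ or $k$. It agrees with $g_0$ near $U_0$, so $C_0$ and $C_1$ are unchanged.

\section{Square integrable cycles and closed forms}\label{s:forms}

From now on fix $T$, $\kappa$ and $f$ as in Condition $(R)$, and $X$ as in Assumption $(X)$. Fix $\delta>0$ so that the Euclidean $3\delta$-neighbourhood of $\{z\le2\}$ is in the interior of $U$. We also require that moving a Euclidean distance $\delta$ within that neighbourhood changes $z$ by at most $\frac14$, and changes each $\mathsf d_k$ along the lift by at most $1$.

\subsection{The cycles}\label{s:cycles}

Fix $k$ and take $c_0$ from Lemma \ref{energy}. The linear contraction $(\gamma,\nu)\mapsto(r\gamma,\nu)$, $0\le r\le1$, gives a finite chain of guides $\sF_*$ with $\partial\sF_*=\sA_{c_0}$. Apply Proposition \ref{guide} to the cubes of $\sF_*$ and of the $\sF_c$, $c\ge c_0$. Take $\varepsilon_0\le\delta$ so small that $z=0$ on the $2\varepsilon_0$-neighbourhood of $U_0$.

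\begin{proposition}\label{cycle}
The series
\[
Z_k=\kappa^{-c_0}Z_{\sF_*}+\sum_{c\ge c_0}\kappa^{-c}Z_{\sF_c}
\]
converges absolutely in the dual of $L^2\Lambda^q$, and $Z_k$ vanishes on $d\mathcal D^{q-1}$.
\end{proposition}

\begin{proof}
We have $2\ell^2/T=2(c+r)\log\kappa$. So by Lemma \ref{energy} and (\ref{rho}), on $\sF_c$ and $\sA_c$,
\[
\mathcal E(\gamma)+C_1\nu\le2c\log\kappa+(C_0+C_1-4\rho)\nu+C\le2c\log\kappa-2\nu+C .
\]
By (\ref{Znorm}),
\[
\kappa^{-c}\big(\|Z_{\sF_c}\|+\|Z_{\sA_c}\|\big)\le Cc^ae^{-\sqrt c/T},
\]
which is summable. By (\ref{boundary}) and Corollary \ref{stokes}, the partial sum over indices less than $c$ takes the value $\kappa^{-c}Z_{\sA_c}(\varphi)$ on $d\varphi$. This tends to zero.
\end{proof}

\subsection{A probability estimate}

Let $\mathcal O$ be the set of continuous loops $\sigma$ at $x_0$ in the interior of $U$ whose lift $\hat\sigma$ from $\hat x_0$ ends at $\zeta^k\hat x_0$. For these put $\sD(\sigma)=\max_t\mathsf d_k(\hat\sigma_t)$, and let
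\[
\mathcal W=\{\sigma\in\mathcal O:\ \tfrac34\le\max_tz(\sigma_t)\le\tfrac74\}.
\]
Choose $\delta'>0$ so that Riemannian balls of radius $\delta'$ centred in $U$ lie in the chart and have Euclidean diameter less than $\delta/2$. For $\sigma\in\Loop$ let $j(\sigma)$ be the least $j\ge1$ such that $\sigma$ has Riemannian diameter less than $\delta'$ on every dyadic interval of length $2^{-j}T$. Then
\begin{equation}\label{modulus}
\mu(j>i)\le C\exp(-2^i/C).
\end{equation}
Indeed this is the usual exit time estimate for Brownian motion. It transfers to the first half of the bridge by (\ref{density}), and to the second half by time reversal.

\begin{lemma}\label{integrable}
The function
\[
\Psi(\sigma)=4^{qj(\sigma)}\exp\Big(\frac{(\sD(\sigma)+2b+2)^2}{2T}\Big)
\]
is $\mu$-integrable over $\mathcal W$.
\end{lemma}

\begin{proof}
Let $\hat p$ be the Dirichlet heat kernel of the interior of $\hat U$, and $d$ its Riemannian distance. On the diagonal $\hat p_t$ is at most the Dirichlet kernel of $U$, and so at most $Ct^{-n/2}$ for all $t>0$. By Coulhon--Sikora \cite[Theorem 3.3 and \S4]{CS} such a bound implies
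\begin{equation}\label{gauss}
\hat p_t(y,y')\le Ct^{-n/2}\Big(1+\frac{d(y,y')^2}t\Big)^{n/2}\exp\Big(-\frac{d(y,y')^2}{2t}\Big).
\end{equation}

For a large integer $R$ let $\mathcal W_R=\mathcal W\cap\{R\le\sD<R+1\}$, and choose $i$ with $R^3\le2^i<2R^3$. By (\ref{modulus}) the integral of $\Psi$ over $\mathcal W_R\cap\{j>i\}$ is at most $C\exp(CR^2-R^3/C)$. This is summable in $R$.

Suppose $\sigma\in\mathcal W_R$ and $j(\sigma)\le i$. Then there are times $t,t'$ in $(0,T)$, multiples of $2^{-i}T$, with $\mathsf d_k(\hat\sigma_t)\ge R-1$ and $z(\sigma_{t'})\ge\frac12$. Consider any path from $\hat x_0$ to $\zeta^k\hat x_0$ through $\hat\sigma_t$ and $\hat\sigma_{t'}$. Its image in $\Heis$ has length at least $R-1$, and $z$ has total variation at least $1$ along it. By (\ref{wall}) its length is at least $R+2b+4$. So the three distances $d_1,d_2,d_3$ between these four points, taken in order of time, have sum $\mathsf l\ge R+2b+4$.

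Apply (\ref{gauss}) on the three time intervals, or on two if $t=t'$. Their lengths $t_1,t_2,t_3$ are at least $2^{-i}T$, and $\sum d_r^2/t_r\ge\mathsf l^2/T$. So the product of the kernels is at most $CR^a(1+\mathsf l)^ae^{-\mathsf l^2/2T}$. Since $\Gamma$ is nilpotent, $\hat U$ has polynomial volume growth. Integrating over the two points and summing over $t,t'$, we get
\[
\mu\big(\mathcal W_R\cap\{j\le i\}\big)\le CR^a\exp\Big(-\frac{(R+2b+4)^2}{2T}\Big).
\]
On this set $\Psi\le CR^{6q}\exp((R+2b+3)^2/2T)$. The product is at most $CR^ae^{-R/T}$, which is summable. The part of $\mathcal W$ where $\sD$ is bounded is covered by (\ref{modulus}).
\end{proof}

\subsection{The closed forms}

For a Lipschitz loop $y$ at $x_0$ in the interior of $U$, with lift $\tilde y$ to $\tilde U$, define the transgression (cf.\ Chen \cite{Chen})
\[
\tau_y(v_1,\dots,v_{q-1})=\int_0^T\alpha_{\tilde y_t}\big(\dot y_t,v_1(t),\dots,v_{q-1}(t)\big)\,dt .
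\]
This form is closed, because $\alpha$ is closed and the end points of $\tilde y$ are locally constant. The cube of $\sA_c$ indexed by $\eta$ sweeps out the sphere $((w_0,c),\eta)\mathsf s$. Therefore
\begin{equation}\label{period}
\int_{\sA_c}\tau=\pm\kappa^c\sum_\eta f(\eta)^2 .
\end{equation}

To use $\tau$ on Brownian loops we smooth each loop at a scale adapted to it. Let $\mathcal P_J$ be the finite dimensional space of loops at $0$ in $\R^n$ which are linear on the dyadic intervals of length $2^{-J}T$, with the supremum norm. Let $\Pi_J$ denote linear interpolation at the corresponding times. By mollifying Lipschitz functions we obtain the following smooth functions with values in $[0,1]$, whose derivatives are bounded independently of $J$, $j$ and $R$:
\begin{itemize}
\item $\varrho_j$ on $\mathcal P_J$, for $1\le j\le J$, equal to $1$ if $\|\Pi_jy-y\|\le\delta/2$ and to $0$ if $\|\Pi_jy-y\|\ge\delta$;
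\item $\chi$ on $\mathcal P_J$, equal to $1$ if $y\in\mathcal O$ and $\max z(y)\le1$, and to $0$ if $y\notin\mathcal O$ or $\max z(y)\ge\frac32$;
\item $\chi_R$ near the support of $\chi$, equal to $1$ if $\sD(y)\le R$ and to $0$ if $\sD(y)\ge R+1$.
\end{itemize}
For the second, note that the indicator of $\mathcal O$ is locally constant on $\{\max z<3\}$. Define $\Sigma:\mathcal P_J\to\mathcal P_J$ by
\[
\Sigma(y)=\sum_{j=1}^J\varrho_j(y)\prod_{i<j}\big(1-\varrho_i(y)\big)\,\Pi_jy .
\]
The coefficients sum to $1$, since $\varrho_J=1$. Hence $\|\Sigma(y)-y\|\le\delta$. If $\|\Pi_jy-y\|<\delta/2$ then only terms of index at most $j$ occur near $y$. So for such $y$ lying in $U$,
\begin{equation}\label{Sigma}
\sup_t\Big|\frac d{dt}\Sigma(y)_t\Big|+\|D\Sigma_y\|\le C2^j .
\end{equation}

Now set
\[
\phi_{R,J}=\chi_R\,d\chi\wedge\Sigma^*\tau,\qquad\text{so that}\qquad d\phi_{R,J}=d\chi_R\wedge d\chi\wedge\Sigma^*\tau .
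\]
This is a smooth compactly supported $q$-form on $\mathcal P_J=(\R^n)^{2^J-1}$. Extended by zero to $M^{2^J-1}$, it is a cylindrical form.

\begin{proposition}\label{forms}
There is a sequence $J_i\to\infty$ such that the forms $\phi_{k,i}=\phi_{i,J_i}$ satisfy (b) of Lemma \ref{criterion}.
\end{proposition}

\begin{proof}
Let $\sigma=\I(\omega)$ and $y=\Pi_J\sigma$. The forms vanish unless $y\in\mathcal O$, $1\le\max z(y)\le\frac32$ and $\sD(y)\le R+1$. For $d\phi_{R,J}$ we need also $\sD(y)\ge R$.

The form $\tau$ is an integral over $t$ of forms pulled back from $\R^n$, and the other factors are one-forms. So the Hilbert--Schmidt norms of the pull backs by $\I$ are controlled by powers of $\|T\I\|$. By (\ref{growth}) and (\ref{Sigma}), if $\|\Pi_jy-y\|<\delta/2$ then both $|\I^*\phi_{R,J}|^2$ and $|\I^*d\phi_{R,J}|^2$ are at most
\[
C\,4^{qj}\exp\Big(\frac{(\sD(y)+2b+1)^2}{2T}\Big)\big(1+\|T\I\|\big)^{2q+2}.
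\]
By Lemma \ref{TI} the last factor can be dropped after conditioning on $\sigma$.

If $j(\sigma)>J$, use this bound with $j=J$. By (\ref{modulus}) the contribution of such loops tends to zero as $J\to\infty$ with $R$ fixed.

If $j(\sigma)\le J$ we may use $j=j(\sigma)$. Indeed, on each dyadic interval of that level both $y$ and $\Pi_jy=\Pi_j\sigma$ lie in the convex hull of the values of $\sigma$. For the same reason $\|y-\sigma\|<\delta/2$. So $\sigma\in\mathcal W$ and $|\sD(\sigma)-\sD(y)|\le1$. Therefore
\begin{align*}
\limsup_J\|\phi_{R,J}\|_{\amb}^2&\le C\int_{\mathcal W}\Psi\,d\mu,\\
\limsup_J\|d\phi_{R,J}\|_{\amb}^2&\le C\int_{\mathcal W\cap\{\sD\ge R-1\}}\Psi\,d\mu,
\end{align*}
with $C$ independent of $R$. The result follows from Lemma \ref{integrable}.
\end{proof}

\section{The pairing, and proof of Theorem \ref{main}}\label{s:pairing}

By Lemma \ref{criterion} and Propositions \ref{cycle} and \ref{forms}, it remains only to prove the following. Here $\Omega_1$ and $c_0$ are those used to define $Z_{k'}$.

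\begin{proposition}\label{pairing}
$\displaystyle\lim_{i\to\infty}Z_{k'}(\I^*\phi_{k,i})=\pm\,\delta_{kk'}\,\PP(\Omega_1)\sum_\eta f(\eta)^2$.
\end{proposition}

\begin{proof}
The series for $Z_{k'}$ converges absolutely and the norms $\|\phi_{k,i}\|_S$ are bounded, so we may take the limit term by term. Use (\ref{Zcyl}). For each cube $F$ the random variables $1_{\Omega_1}\int_{x^F}\phi_{k,i}$ are bounded in $L^{3/2}$, by Proposition \ref{guide}(ii), (iii) and H\"older's inequality. It is therefore enough to find their limits for almost every sample point of $\Omega_1$. Fix such a point. On each cube the loops $x^\theta$ form a compact set, so $\Pi_{J_i}x^\theta\to x^\theta$ uniformly in $\theta$.

On $\sF_c$ the loops $x^\theta$ stay within $\varepsilon_0$ of $U_0$. For large $i$ we then have $z=0$ along $\Pi_{J_i}x^\theta$, so $d\chi=0$ there and the integral vanishes.

On $\sF_*$ the loops $x^\theta$ and $\Pi_{J_i}x^\theta$ together form a compact set. The function $\sD$ is bounded on its intersection with the closed set $\mathcal O\cap\{\max z\le\frac32\}$. So for large $i$ the cut-off $\chi_i$ equals $1$ wherever it matters, and along this chain $\phi_{k,i}=d(\chi\,\Sigma^*\tau)$. By Stokes' theorem its integral equals that of $\chi\,\Sigma^*\tau$ over the cycle $\theta\mapsto\Pi_{J_i}x^\theta$ corresponding to $\sA_{c_0}$.

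For large $i$ the loops of this cycle are within $2\varepsilon_0$ of their guides, which have class $\zeta^{k'}$. So $\chi=\delta_{kk'}$ on it. Its image under $\Sigma$ is within $3\delta$ of $\sA_{c_0}$, and hence is linearly homotopic to $\sA_{c_0}$ in the interior of $U$. Since $\tau$ is closed, (\ref{period}) shows that the integral is $\pm\delta_{kk'}\kappa^{c_0}\sum_\eta f(\eta)^2$. Multiply by $\kappa^{-c_0}$ and take the expectation.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{remark}
(1) The assumption $q\ge2$ enters in Lemma \ref{chain}, where a relation in $\pi_q(U)$ is turned into a homology between cycles of loops. Thus the first degree in which injectivity fails is the first not covered by Kusuoka's announcement.

(2) The construction needs the exact relation $T\log\kappa=4\pi$, and we have no example in which (\ref{hodge}) fails on a whole interval of times. It is natural to ask whether, for each compact simply connected Riemannian manifold, (\ref{hodge}) holds for all but countably many $T$. Theorem \ref{main} shows that such an exceptional set can be dense near zero.
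\end{remark}

\section{Two-forms on Bismut tangent spaces}\label{s:bismut}

Elworthy and Li \cite{ELforms} define the space $\HH^q_\sigma$ of admissible $q$-vectors at a path $\sigma$ to be the image of $\Lambda^qH$ under $\E\{\Lambda^qT\I\,|\,x=\sigma\}$, with the quotient norm. For $q=1$ it is the Bismut tangent space. Use the same definition along loops, with $\E_0$ in place of $\E$. For a cylindrical form $\phi$ we then have
\[
|\phi|_{(\HH^q_\sigma)^*}=\big|\E_0\{\I^*\phi\,|\,x=\sigma\}\big|_{\Lambda^qH^*}.
\]
Let $\mathcal N_\sigma$ be the span of those exterior products of evaluation covectors at $\sigma$ in which one of the times is $T$. Its annihilator in $\HH^q_\sigma$ consists of the $q$-vectors tangent to the loop space. The $L^2$ norm of the restriction of $\phi$ to these is given by
\[
\|\phi\|_\HH^2=\int\inf_{\phi'\in\mathcal N_\sigma}|\phi+\phi'|^2_{(\HH^q_\sigma)^*}\,d\mu(\sigma).
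\]
By Jensen's inequality $\|\phi\|_\HH\le\|\phi\|_{\amb}$ in every degree. The next lemma is the analogue for two-forms of the pull back estimate in \cite[\S3.3]{EL}.

\begin{lemma}\label{two}
For cylindrical two-forms, $\|\phi\|_S\le C\|\phi\|_\HH$.
\end{lemma}

\begin{proof}
Condition on $x=\sigma$. Let $W_t$ be damped parallel translation and $u_t=W_t^{-1}T\I_t$. By (\ref{filter}),
\[
du_t(h)=\sum_jS_j(t)u_t(h)\,d\beta^j_t+E_t\dot h_t\,dt,\qquad E_t=W_t^{-1}X(\sigma_t).
\]
Here the $S_j$, the map $E_t$ and its right inverse $Y(\sigma_t)W_t$ are non-random and bounded independently of $\sigma$. For $u=u(h)$ and $u'=u(h')$,
\[
d(u\otimes u')=du\otimes u'+u\otimes du'+\sum_j(S_j\otimes S_j)(u\otimes u')\,dt .
\]
Remove the last term by variation of constants. This expresses $u_t\otimes u'_t$, and hence every $u_r\otimes u_t'$, by iterated It\^o integrals with non-random kernels. So for a cylindrical two-form $\phi$ there is a bounded non-random kernel $\mathsf k$, with values in bilinear forms, such that
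\[
\I^*\phi(h,h')=\iint_{r<t}\mathsf k(r,t)(du_r,du'_t)+\iint_{t<r}\mathsf k(r,t)(du_r,du'_t).
\]
The expectation of this is $\iint\mathsf k(r,t)(E_r\dot h_r,E_t\dot h'_t)\,dr\,dt$. Therefore $\|\mathsf k\|_{L^2}\le C|\phi|_{(\HH^2_\sigma)^*}$.

Let $\mathsf f$ be adapted, with values in $\mathcal G\otimes T^*_{x_0}M$ for some Hilbert space $\mathcal G$. The Burkholder--Davis--Gundy inequality and Lemma \ref{TI} give, for $p\ge2$,
\[
\Big\|\int\mathsf f_t\,du_t\Big\|_{L^p(\mathcal G\otimes H^*)}\le C_p\Big(\int\|\mathsf f_t\|_{L^{2p}}^2\,dt\Big)^{1/2}.
\]
Apply this with $p=4$ to the inner integrals and with $p=2$ to the outer ones. We obtain
\[
\E_0\{|\I^*\phi|^2\,|\,x=\sigma\}\le C\|\mathsf k\|^2_{L^2}\le C|\phi|^2_{(\HH^2_\sigma)^*}.
\]
Adding an element of $\mathcal N_\sigma$ to $\phi$ does not change the restriction of $\I^*\phi$ to $TS$. Take the infimum over such elements and integrate in $\sigma$.
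\end{proof}

Complete the cylindrical two-forms under $\|\cdot\|_\HH$. Call an element of the completion \emph{closed} if it is the limit of cylindrical forms $\phi_i$ with $\|d\phi_i\|_\HH\to0$. Call it \emph{harmonic} if it is also orthogonal to $d\phi$ for every cylindrical one-form $\phi$. These definitions do not require $d$ to be closable for the norms $\|\cdot\|_\HH$. Whenever it is, they describe the kernel of the corresponding operator $dd^*+d^*d$.

\begin{theorem}\label{bismut}
For the metrics and times of Theorem \ref{main} with $q=2$, the harmonic two-forms for the norm $\|\cdot\|_\HH$ form an infinite dimensional space.
\end{theorem}

\begin{proof}
By Lemma \ref{two} each functional $\phi\mapsto Z_k(\I^*\phi)$ extends continuously to the completion. It vanishes on exact cylindrical forms. The forms $\phi_{k,i}$ are bounded for $\|\cdot\|_\HH$, and $\|d\phi_{k,i}\|_\HH\to0$. On taking convex combinations we see that their weak limit points are closed. The closed forms are a closed subspace containing the exact ones, so we can project as in Lemma \ref{criterion}. Proposition \ref{pairing} shows that the resulting harmonic forms are linearly independent.
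\end{proof}

\end{document}
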